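\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{cell}{Cell lemma}
\newtheorem*{resolvent}{Resolvent lemma}
\newtheorem*{slow}{Slow variation lemma}
\newtheorem*{rigid}{Rigidity lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J_c}
\newcommand{\gen}{\mathcal L}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Recurrence and ratio mixing of geodesic flows]{Recurrence and ratio mixing of geodesic flows in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A40, 37D40, 58J65}
\keywords{Geodesic flow, Liouville measure, Hopf dichotomy, Krickeberg mixing, rational weak mixing, multiple recurrence, heat kernel, infinite ergodic theory.}

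\begin{abstract}
Consider a complete manifold of pinched negative curvature whose curvature tensor has bounded derivative. We prove that its geodesic flow is ergodic for the Liouville measure if and only if its Brownian motion is recurrent, and that the flow is then mixing of all orders in the ratio sense of Hopf and Krickeberg. We also determine, from the heat kernel, the orders for which it is multiply recurrent and rationally weakly mixing. No symmetry and no bound on the injectivity radius is assumed.
\end{abstract}
\maketitle

\section*{\S0 Introduction}

\subsection*{Geodesic flows}
Let $V$ be a complete, connected Riemannian manifold of dimension $n\ge2$. We suppose throughout that
\begin{equation}\tag{{\tt Curv}}\label{Curv}
\begin{gathered}
\text{the sectional curvatures lie in $[-b^2,-1]$ for some $b\ge1$, and}\\
\text{the covariant derivative of the curvature tensor is bounded.}
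\end{gathered}
\end{equation}
Write $\pi:X\to V$ for the unit tangent bundle, $g_t$ for the geodesic flow, and $\mu$ for the Liouville measure, normalized to project to the Riemannian volume. The case of interest is $\mu(X)=\infty$.

Let $\Delta\ge0$ be the Laplacian, let $p_t$ be the kernel of $e^{-t\Delta}$, and fix $o\in V$. The manifold is \emph{recurrent} if $\int_1^\infty p_t(o,o)\,dt=\infty$. Equivalently, its Brownian motion is recurrent.

\subsection*{Mixing in infinite measure}
Let $\J$ be the collection of precompact Borel sets $A\subset X$ with $\mu(\partial A)=0$. The flow is \emph{multiply Krickeberg mixing} with \emph{rate} $u(t)>0$ if, for all $N\ge1$ and $A_0,\dots,A_N\in\J$,
\begin{equation}\tag{{\tt Mix}}\label{Mix}
\frac{\mu\big(\bigcap_{i=0}^Ng_{-t_i}A_i\big)}{\prod_{i=1}^Nu(t_i-t_{i-1})}\longrightarrow\prod_{i=0}^N\mu(A_i)
\qquad\text{as }\min_i\,(t_i-t_{i-1})\to\infty .
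\end{equation}
The case $N=1$ is the ratio mixing of Hopf \cite{H1} and Krickeberg \cite{Kr}.

Let $\tau>0$ and let $d\ge1$ be an integer. The map $g_\tau$ is \emph{rationally weakly mixing of order $d$} if, for some rate $u$, we have $a_d(N):=\sum_{k=1}^Nu(k\tau)^d\to\infty$ and
\begin{equation}\tag{{\tt RWM}}\label{RWM}
\frac1{a_d(N)}\sum_{k=1}^N\Big|\mu\Big(\bigcap_{i=0}^dg_{-ik\tau}A_i\Big)-u(k\tau)^d\prod_{i=0}^d\mu(A_i)\Big|\xrightarrow[N\to\infty]{}0
\end{equation}
for \emph{all} precompact Borel sets $A_i$ (see \cite{A,AN,AT}). It is \emph{$d$-recurrent} if $\mu(A)>0$ implies $\mu(\bigcap_{i=0}^dg_{-ik\tau}A)>0$ for some $k\ge1$.

\subsection*{What's new}
Aaronson and Terhesiu \cite{AT} deduced \eqref{Mix}, and \eqref{RWM} with $d=2$, for cyclic covers of compact hyperbolic surfaces from a local limit theorem. Their method needs the deck group. We show that recurrence alone produces mixing.

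The flow is ergodic exactly when $V$ is recurrent (theorem 1). This extends the Hopf--Tsuji--Sullivan theorem to the Liouville measure in variable curvature.

Whenever the flow is ergodic, it satisfies \eqref{Mix} (theorem 2).

It satisfies \eqref{RWM} exactly when $\int_1^\infty p_t(o,o)^d\,dt=\infty$, and otherwise it is not even $d$-recurrent (theorem 3).

\section*{\S1 Background}

\subsection*{Hopf's dichotomy}
That conservativity implies ergodicity goes back to Hopf \cite{H2}. In constant curvature, the equivalence with recurrence of $V$ is due to Tsuji \cite{Ts} and Sullivan \cite{Su}, and rational ergodicity to Aaronson and Sullivan \cite{AS}. These results rest on the coincidence of visual and harmonic measures at infinity, which fails in variable curvature.

In variable curvature, Kaimanovich \cite{Ka} proved the equivalence for the invariant measure built from harmonic measure. Roblin \cite{Ro} and Paulin, Pollicott and Schapira \cite{PPS} gave criteria in terms of Poincar\'e series. For covers of compact manifolds see \cite{Re,Gu}. We know of no earlier criterion in terms of Brownian motion for the Liouville measure of a general $V$.

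\subsection*{Ratio mixing}
For abelian covers, ratio mixing comes with an explicit rate; see \cite{AT,OP,Pa,DN} and, for full expansions, \cite{CLM}. Ratio limit theorems for other group extensions are in \cite{GT}. Boulanger \cite{Bo} compared orbit counting with the heat kernel in constant curvature, by spectral theory.

Recurrence does not give ratio mixing for formal reasons: an aperiodic recurrent Markov chain need not have the ratio limit property. Kingman and Orey \cite{KO} showed that it does under a uniform aperiodicity condition.

\subsection*{Lifts}
Let $Y$ be the unit tangent bundle of the universal cover $\widetilde V$, with the Sasaki metric and the Liouville measure, still denoted by $\mu$. Then $X=\Gamma\backslash Y$, where $\Gamma$ is the fundamental group. We identify functions on $V$ or $X$ with their lifts to $Y$. The notation $B(x,R)$ always means a ball in $Y$. For bounded $R$, its measure is comparable with $R^{2n-1}$, uniformly in $x$.

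If $\Theta\ge0$ on $Y\times Y$ is invariant under the diagonal action of $\Gamma$, then
\begin{equation}\tag{{\tt U}}\label{U}
\int_X\!\int_Y\Theta(x,y)\,d\mu(y)\,d\mu(x)=\int_X\!\int_Y\Theta(x,y)\,d\mu(x)\,d\mu(y),
\end{equation}
since both sides are the integral over $\Gamma\backslash(Y\times Y)$. Hence the operator
\[
M_Rh(x):=\int_{B(x,R)}h\,d\mu
\]
is bounded on $L^1(X)$, $L^\infty(X)$ and $L^2(X)$. We make local estimates in $Y$ and integrate them by \eqref{U}, so the injectivity radius of $V$ plays no role.

\subsection*{Product charts}
The strong stable and unstable leaves $W^s,W^u$ in $Y$ project to horospheres. We give them the metric of these horospheres and denote leafwise gradients by $\nabla^s,\nabla^u$. For $t\ge0$, the map $g_t$ multiplies unstable lengths by a factor in $[e^t,e^{bt}]$ and stable lengths by a factor in $[e^{-bt},e^{-t}]$. Also $\|Dg_t\|\le Ce^{b|t|}$.

Let $D$ be the open unit ball in $\R^{n-1}$. There are constants $\alpha,r\in(0,1)$ and $C,R>1$ such that each $x\in Y$ has a \emph{chart}: a homeomorphism $\Psi_x$ from $D\times D\times\R$ onto an open subset of $Y$, whose coordinates $(p,q,s)$ have the following properties.
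\begin{itemize}
\item[(P1)] The flow is translation in $s$. The sets where $q$ and $s$ are constant lie in stable leaves. The sets where $p$ and $s+\beta(p,q)$ are constant lie in unstable leaves, where $|\beta|\le1$ and $\beta(p,0)=\beta(0,q)=0$.
\item[(P2)] $d\mu=w(p,q)\,dp\,dq\,ds$. On $\{|s|\le10\}$, the maps $\Psi_x^{\pm1}$ and the functions $\beta,w,1/w$ are $\alpha$-H\"older, with uniform bounds. Moreover
\[
B(x,r)\subset\{|s|<1\},\qquad \{|s|\le10\}\subset B(x,R).
\]
\item[(P3)] $\sup|\beta|\ge1/C$.
\end{itemize}
We call the sets in (P1) stable and unstable \emph{plaques} when $|s|\le8$, respectively $|s+\beta|\le8$. Their leafwise diameters are uniformly bounded. The conditional measures of $\mu$ on them are uniformly comparable with leaf volume.

To construct the chart, identify $D$ with balls of a fixed small radius about $x$ in $W^s(x)$ and in $W^u(x)$. Let $\Psi_x(p,q,0)$ be the vector of $W^s(q)$ whose geodesic has the same backward endpoint as that of $p$. Then (P1), (P2) and the statement on conditional measures are the H\"older regularity and absolute continuity of the Anosov foliations. See \cite{An,Br}, and \cite[Chapter 7]{PPS} for the noncompact setting \eqref{Curv}. The density $w$ is the product of an angle factor and two holonomy Jacobians. The logarithm of each Jacobian is the integral of the difference of a bounded H\"older function along two exponentially converging orbits.

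Property (P3) comes from the contact form $\vartheta$ (cf.\ \cite[Appendix B]{L}). Since $\vartheta$ vanishes on strong leaves, $\beta(p,q)$ is its integral around the loop through $x$, $p$, $\Psi_x(p,q,-\beta)$, $\Psi_x(p,q,0)$, $q$. Choose unit stable and unstable vectors $v^s,v^u$ at $x$ with $|d\vartheta(v^s,v^u)|\ge1/C$, and take $p,q$ at distance $\rho$ in these directions. The splitting is uniformly continuous, so Stokes' theorem gives $|\beta(p,q)|=\rho^2|d\vartheta(v^s,v^u)|+o(\rho^2)$, uniformly in $x$. Fixing a small $\rho$ gives (P3).

After decreasing $r$ and increasing $R$, one chart serves for all points close to $x$. We therefore take $x\mapsto\Psi_x$ to be $\Gamma$-equivariant and constant on the pieces of a countable Borel partition. This makes all choices below measurable.

\subsection*{Local seminorms}
Let $B_x:=\Psi_x\{|s|<5\}$. Let $\T_x$ be the set of real functions with compact support in $B_x$ whose $C^\alpha$ norm in the coordinates is at most $1$. We use three subsets of $\T_x$:
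\begin{itemize}
\item $\T_x^0$, the functions with $\int\phi\,d\mu=0$;
\item $\T_x^u$, the functions with $\int\phi w\,dq=0$ on every unstable plaque;
\item $\T_x^s$, the functions with $\int\phi w\,dp=0$ on every stable plaque.
\end{itemize}
For locally integrable $h$, put
\[
|h|_x:=\sup_{\phi\in\T_x}\Big|\int_Yh\phi\,d\mu\Big|,
\]
and define $|h|^0_x,|h|_x^u,|h|^s_x$ by taking the supremum over the corresponding subset.

The members of $\T_x$ are uniformly bounded in $C^\gamma(Y)$, where $\gamma:=\alpha^2$. Conversely, a function of Lipschitz norm at most $1$ with compact support in $B(x,r)$ lies in $C\T_x$. In particular
\[
\chi_x(y):=\frac{(r/2-d(x,y))_+}{\int_Y(r/2-d(x',y))_+\,d\mu(x')}
\]
lies in $C\T_x$, and $\int_Y\chi_x\,d\mu(x)=1$.

Apply the Poincar\'e inequality on a leaf ball containing each plaque, and integrate over the plaques in a larger chart. After increasing $R$, this gives
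\begin{equation}\tag{{\tt Poi}}\label{Poi}
|h|_x^u\le C\,M_R|\nabla^uh|(x),\qquad |h|_x^s\le C\,M_R|\nabla^sh|(x).
\end{equation}

\subsection*{Cells}
A \emph{cell} is an open coordinate cube in the part $\{|s|<1\}$ of a chart, which embeds in $X$ and is regarded as a subset of $X$. Cells belong to $\J$. Write $A^\e$ for the $\e$-neighbourhood of $A\subset X$. For finite intersections
\[
P=\bigcap_ig_{t_i}A_i,\qquad Q=\bigcap_jg_{-t'_j}A'_j\qquad(t_i,t'_j\ge0),
\]
let $P_\e,Q_\e$ be the same intersections formed with $A_i^\e$ and $(A'_j)^\e$.

\begin{cell}
Given $\e>0$, every cell $B$ with sufficiently short sides satisfies, for all such $P$ and $Q$,
\begin{align}
\mu(P\cap B\cap Q)\,\mu(B)&\le e^\e\,\mu(P_\e\cap B)\,\mu(B\cap Q_\e),\tag{C1}\label{C1}\\
\mu(P\cap B)\,\mu(B\cap Q)&\le e^\e\,\mu(P_\e\cap B\cap Q_\e)\,\mu(B).\tag{C2}\label{C2}
\end{align}
\end{cell}

\begin{proof}
Let $P'$ consist of the points of $B$ which share their $p$ coordinate with a point of $P\cap B$. Define $Q'$ similarly, using $Q$ and $q$. In a small cell, points with equal $p$ stay $\e$-close in the past, and points with equal $q$ stay $\e$-close in the future. So $P\cap B\subset P'\subset P_\e$ and $Q\cap B\subset Q'\subset Q_\e$. Since $w$ is nearly constant on $B$, the ratio of $\mu(P'\cap Q')\mu(B)$ to $\mu(P')\mu(Q')$ lies between $e^{-\e}$ and $e^\e$.
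\end{proof}

\section*{\S2 Results}

\subsection*{General assumptions}
The only standing assumption is \eqref{Curv}. It holds for every complete hyperbolic manifold and, after scaling, for every cover of a closed manifold of negative curvature. Cusps and arbitrarily short closed geodesics are allowed.

\subsection*{Statements}

\begin{theorem}
The following are equivalent:
\begin{itemize}
\item[(a)] $V$ is recurrent;
\item[(b)] the geodesic flow is conservative for the Liouville measure;
\item[(c)] the geodesic flow is ergodic for the Liouville measure.
\end{itemize}
If they fail, then almost every geodesic tends to infinity in both directions.
\end{theorem}

\begin{theorem}
If $V$ is recurrent, then its geodesic flow is multiply Krickeberg mixing. The rate satisfies $u(t+s)\sim u(t)$ as $t\to\infty$ for each fixed $s$, and
\[
\int_0^Tu(t)\,dt\ \asymp\ \int_1^Tp_t(o,o)\,dt\qquad(T\to\infty).
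\]
\end{theorem}

\begin{theorem}
For each integer $d\ge1$ and each $\tau>0$, the following are equivalent:
\begin{itemize}
\item[(a)] $\int_1^\infty p_t(o,o)^d\,dt=\infty$;
\item[(b)] $g_\tau$ is rationally weakly mixing of order $d$;
\item[(c)] $g_\tau$ is $d$-recurrent.
\end{itemize}
\end{theorem}

\subsection*{Examples}
The facts about recurrence used here can be found in \cite{Gr}.

(i) If the balls of radius $\rho$ about $o$ in $V$ have volume $O(\rho^2)$, then the flow is ergodic and multiply Krickeberg mixing.

(ii) Among metrics satisfying \eqref{Curv}, ergodicity is invariant under bi-Lipschitz changes of metric. For surfaces it depends only on the conformal structure.

(iii) Let $E\subset\mathbb C$ be a closed set of logarithmic capacity zero with at least two points. The hyperbolic surface $\mathbb C\setminus E$ is recurrent, so its geodesic flow is rationally weakly mixing. For $E=\mathbb Z$ this was anticipated in \cite[\S3]{AT}.

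(iv) On a cyclic cover of a closed manifold, $p_t(o,o)\asymp t^{-1/2}$. So theorem 3(a) holds exactly for $d\le2$.

Unlike a local limit theorem, theorem 2 gives no exact formula for $u$. It also says nothing about mixing on transient manifolds.

\subsection*{Methods}
Theorem 1 comes from comparing the resolvents of the flow and of $\Delta$. We use a negative Sobolev norm along unstable leaves, in the spirit of anisotropic spaces (see \cite{L}), which is monotone under the flow. A quantitative form of Hopf's argument shows that its dissipation controls a Dirichlet integral on $V$. The symmetry $v\mapsto-v$ then supplies an analogue of the sector condition for mean zero random walks \cite{V}.

The main point of theorem 2 is that a bounded change of time hardly changes a correlation. As in \cite{KO}, we use that conditioning on an event of subexponential probability cannot overcome a large deviation bound. Here this forces the conditioned measure to be nearly uniform along stable and unstable leaves at most intermediate times. Property (P3) then gives uniformity along the flow.

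The passage from $\J$ to Borel sets in theorem 3 follows the second moment method of \cite{AS,AN}.

\subsection*{Plan of the paper}
In \S3 we prove the theorems, given a resolvent lemma and a slow variation lemma. These are proved in \S4 and \S5. The second uses a local rigidity lemma, which is proved in the appendix (\S6).

\section*{\S3 Proofs}

\subsection*{Notations}
We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and norm of $L^2(X)$, and
\[
\mu(\phi):=\int_X\phi\,d\mu,\quad c_t(\phi,\psi):=\mu(\phi\cdot\psi\circ g_t),\quad m_t(A,A'):=\mu(A\cap g_{-t}A').
\]
Constants $C$ may depend on fixed sets and functions, but not on time or on the spectral parameter. The symbol $\asymp$ means that a ratio is bounded above and below by positive constants.

\subsection*{The resolvent lemma statement}
For real $f\in C_c^\infty(X)$, let $f_V$ be its average over the fibres of $\pi$. For $\Re\lambda>0$ and $\omega>0$ put
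\[
h_\lambda:=\int_0^\infty e^{-\lambda t}f\circ g_t\,dt,\quad G(\lambda):=\la h_\lambda,f\ra,\quad H(\omega):=\la(\omega+\Delta)^{-1}f_V,f_V\ra .
\]

\begin{resolvent}
There is $\lambda_0>0$ such that, for $\Re\lambda>0$ and $|\lambda|\le\lambda_0$:
\begin{itemize}
\item[(i)] $1+|G(\lambda)|\asymp1+H(|\lambda|)$;
\item[(ii)] $|\la h_\lambda,\phi\ra|\le C_\phi\,(1+|G(\lambda)|)^{1/2}$ for each $\phi\in C_c^\infty(X)$ with $\mu(\phi)=0$.
\end{itemize}
\end{resolvent}

The function $H$ is the Laplace transform of the decreasing function $\mathfrak p(t):=\la e^{-t\Delta}f_V,f_V\ra$. If $f\ge0$ and $f\ne0$, then $\mathfrak p(t)\asymp p_t(o,o)$ for $t\ge2$, by the local parabolic Harnack inequality and the monotonicity of $p_t(o,o)$.

\subsection*{Proof of theorem 1 given the resolvent lemma}
Suppose first that $V$ is not recurrent. Then $H$ is bounded for each $f\ge0$ in $C_c^\infty(X)$, so $\int_\R c_t(f,f)\,dt<\infty$. Hence almost every orbit spends a finite time in each compact set, and so tends to infinity in both directions. This excludes (b). It also excludes (c), under which almost every orbit would be dense.

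Suppose now that $V$ is recurrent.

\smallskip\noindent\emph{Comparison of correlations.}
Let $f,\phi\ge0$ in $C_c^\infty(X)$ have integral $1$. As $\lambda\downarrow0$, part (i) gives $G(\lambda)\to\infty$. Part (ii), applied to $\phi-f$, then gives $\la h_\lambda,\phi\ra\to\infty$. Thus
\begin{equation}\label{div}
\int_0^\infty m_t(U,U')\,dt=\infty\quad\text{for all nonempty open }U,U'\subset X.
\end{equation}

We claim that, for $A$ precompact and $U\neq\emptyset$ open, there are finitely many $\ell_j\ge0$ with
\begin{equation}\label{har}
m_t(A,A)\le C\sum_jm_{t+\ell_j}(U,U)\qquad(t\ge0).
\end{equation}
Choose $\e>0$ and a nonempty open $U_1$ with $U_1^{2\e}\subset U$. Cover $A$ by finitely many small cells $B$. For each, \eqref{div} gives $\ell\ge0$ with $m_\ell(B,U_1)>0$, and \eqref{C2} gives
\[
m_t(A,B)\le C\,m_{t+\ell}(A^\e,U_1^\e).
\]
Next cover $A^\e$ by finitely many small cells $B'$, and choose $\ell'\ge0$ with $m_{\ell'}(U_1,B')>0$. By \eqref{C2} again, $m_{t+\ell}(B',U_1^\e)\le Cm_{t+\ell+\ell'}(U,U)$. This proves \eqref{har}.

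\smallskip\noindent\emph{The rate.}
Put
\[
K:=(n+1)b,\qquad \kappa(s):=\tfrac K2e^{-K|s|},\qquad \phi^*:=\int_\R\kappa(s)\,\phi\circ g_s\,ds .
\]
For the rest of this section, and in \S5, fix $f\ge0$ in $C_c^\infty(X)$ with $\mu(f)=1$. Define
\begin{equation}\label{rate}
u(t):=c_t(f^*,f^*)=\int_\R(\kappa*\kappa)(s)\,c_{t+s}(f,f)\,ds .
\end{equation}
This function is even, positive and bounded, and $u(t+s)\le e^{K|s|}u(t)$. Since $c_t(f,f)$ is bounded and $\kappa$ has a first moment,
\begin{equation}\label{intu}
\int_0^Tu(t)\,dt=\int_0^Tc_t(f,f)\,dt+O(1)\xrightarrow[T\to\infty]{}\infty .
\end{equation}

For precompact $A$ and $t_0\le\dots\le t_N$ we have
\begin{equation}\label{multi}
\mu\Big(\bigcap_{i=0}^Ng_{-t_i}A\Big)\le C_{A,N}\prod_{i=1}^Nu(t_i-t_{i-1}).
\end{equation}
For $N=1$, use \eqref{har} with a set $U$ on which $f^*$ is bounded below. For the inductive step, shift time so that $t_{N-1}=0$, cover $A$ by finitely many small cells, and apply \eqref{C1}.

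\smallskip\noindent\emph{Conservativity and ergodicity.}
Let $A:=\operatorname{supp}f$ and $S_T:=\int_0^T1_A\circ g_t\,dt$. By \eqref{intu} and \eqref{multi}, for large $T$,
\[
\int_AS_T\,d\mu\ge C^{-1}\int_0^Tu,\qquad \int_AS_T^2\,d\mu\le C\Big(\int_0^Tu\Big)^2 .
\]
By the Paley--Zygmund inequality, $S_T\to\infty$ on a set of positive measure. So the conservative part is not null.

The rest is Hopf's argument. Suppose that a function agrees a.e.\ with one which is constant on weak stable leaves, and also with one which is constant on weak unstable leaves. In a chart it is then a.e.\ a function of $q$ alone and of $p$ alone. Since $X$ is connected, it is a.e.\ constant.

The function
\[
\varrho(x):=\exp\big(-nb\,d(o,\pi x)\big)
\]
is integrable on $X$ by volume comparison, and $\log\varrho$ is Lipschitz. Modulo null sets, the conservative part equals each of the sets $\{\int_0^\infty\varrho\circ g_{\pm t}\,dt=\infty\}$. These are unions of weak stable and of weak unstable leaves, respectively. Hence the flow is conservative.

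For $\phi\in C_c^\infty(X)$, Hopf's ratio ergodic theorem shows that the ratios $\int_0^T\phi\circ g_{\pm t}\,dt\big/\int_0^T\varrho\circ g_{\pm t}\,dt$ have the same limit a.e. These limits are constant on weak stable and weak unstable leaves, respectively. So they are a.e.\ constant, and the flow is ergodic. \qed

\subsection*{The slow variation lemma statement}

\begin{slow}
Let $V$ be recurrent and let $u$ be as in \eqref{rate}. As $t\to\infty$:
\begin{itemize}
\item[(i)] $\log u(t)=o(t)$;
\item[(ii)] for each $\tau\in\R$ we have $u(t+\tau)\sim u(t)$, and
\[
c_{t+\tau}(\phi,\psi)-c_t(\phi,\psi)=o(u(t))\qquad\text{for all }\phi,\psi\in C_c^\infty(X).
\]
\end{itemize}
\end{slow}

\subsection*{Proof of theorem 2 given the two lemmas}
\

\smallskip\noindent\emph{The case $N=1$.}
Define measures $\Lambda_t$ on $X\times X$ by $\Lambda_t(\phi\otimes\psi):=c_t(\phi,\psi)/u(t)$. By \eqref{multi} they are uniformly bounded on compact sets. Let $\Lambda$ be a vague limit along some sequence $t_j\to\infty$. We must show that $\Lambda=\mu\times\mu$. By the slow variation lemma, $\Lambda$ is invariant under the flow in each variable separately.

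Fix $\phi\ge0$ in $C_c^\infty(X)$. The invariant Radon measure $\nu:=\Lambda(\phi\otimes\cdot\,)$ is the limit of $(\phi\circ g_{-t_j})\mu/u(t_j)$. The oscillation of $\phi\circ g_{-t}$ on unstable plaques is $O(e^{-t})=o(u(t))$. So the lift of $\nu$ annihilates $\T_x^u$. In particular it annihilates
\[
w^{-1}\zeta_1(p)\,\zeta_2(q)\,\zeta_3(s+\beta)
\]
whenever $\zeta_1,\zeta_2\in C_c^\infty(D)$, $\zeta_3\in C_c^\infty(-4,4)$ and $\int\zeta_2=0$. Thus $w^{-1}\nu$ is locally the product of $dq$ with a measure in the variables $(p,s+\beta)$. It follows that a $\mu$-null Borel set which is a union of weak stable leaves is $\nu$-null.

For $\psi\in C_c^\infty(X)$, consider the set where
\[
\int_0^Tf\circ g_t\,dt\to\infty\qquad\text{and}\qquad\frac{\int_0^T\psi\circ g_t\,dt}{\int_0^Tf\circ g_t\,dt}\to\mu(\psi).
\]
It is a union of weak stable leaves, and it is $\mu$-conull by theorem 1. So it is $\nu$-conull. Hence $\nu$ is conservative, and the ratio ergodic theorem for $\nu$ gives $\nu(\psi)=\nu(f)\mu(\psi)$.

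The same argument with time reversed applies to the first variable. Therefore $\Lambda=c\,\mu\times\mu$ for some $c\ge0$.

Since $u$ is even and $u(t+1)\sim u(t)$, we have $u(t+s)\le Ce^{|s|}u(t)$ for all real $s,t$. So $c_{t+s}(f,f)\le Ce^{|s|}u(t)$ by \eqref{multi}. Divide \eqref{rate} by $u(t)$ and let $t=t_j\to\infty$. As $K>1$, dominated convergence gives $c=1$. This proves \eqref{Mix} for $N=1$.

\smallskip\noindent\emph{The inductive step.}
Let $N\ge2$, shift time so that $t_{N-1}=0$, and put
\[
P:=\bigcap_{i\le N-2}g_{-t_i}A_i,\qquad Q:=g_{-t_N}A_N,\qquad \Pi:=\prod_{i=1}^Nu(t_i-t_{i-1}).
\]
Let $A_i^{-\e}:=X\setminus(X\setminus A_i)^\e$. For all but countably many $\e$, the sets $A_i^{\pm\e}$ belong to $\J$. For a small cell $B$, the cell lemma and the inductive hypothesis show that all limit points of $\mu(P\cap B\cap Q)/\Pi$ lie between
\[
e^{-\e}\mu(B)\prod_{i\ne N-1}\mu(A_i^{-\e})\qquad\text{and}\qquad e^{\e}\mu(B)\prod_{i\ne N-1}\mu(A_i^{\e}).
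\]
The set $A_{N-1}$ contains a finite disjoint union of small cells, and is covered by finitely many small cells, with total measure within $\e$ of $\mu(A_{N-1})$ in both cases. To see this, cut it into members of $\J$ which lie in embedded parts of charts, and use a grid in each. Summing over the cells and letting $\e\to0$ gives \eqref{Mix}.

\smallskip\noindent\emph{The size of the rate.}
Let $a(T):=\int_0^Tc_t(f,f)\,dt$ and $\mathfrak a(T):=\int_0^T\mathfrak p(t)\,dt$. Since $\mathfrak a$ is concave, $H(1/T)\asymp\mathfrak a(T)$. So $G(1/T)\asymp\mathfrak a(T)$ for large $T$, and $a(T)\le eG(1/T)\le C\mathfrak a(T)$. Consequently, for an integer $L\ge1$,
\begin{align*}
C^{-1}\mathfrak a(T)\le G(1/T)&\le a(LT)+\sum_{j\ge L}e^{-j}a((j+1)T)\\
&\le a(LT)+C\,\mathfrak a(T)\sum_{j\ge L}(j+1)e^{-j}.
\end{align*}
For a large fixed $L$ this gives $\mathfrak a(LT)\le L\mathfrak a(T)\le Ca(LT)$. Thus $a\asymp\mathfrak a$, and \eqref{intu} completes the proof. \qed

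\subsection*{Proof of theorem 3}
Clearly (b) implies (c). If $V$ is not recurrent, then (a) fails, and (c) fails by theorem 1. So assume that $V$ is recurrent. We first show that
\begin{equation}\label{Ld}
u\in L^d(\R_+)\iff\mathfrak p\in L^d(\R_+).
\end{equation}
For $d=1$ neither function is integrable. Let $d\ge2$ and $c(t):=c_t(f,f)1_{t>0}$, so that $c\sim u$ by theorem 2. We have
\[
\frac{G(1/T)}T=\int_0^\infty e^{-s}c(sT)\,ds,\qquad \frac{H(1/T)}T=\int_0^\infty e^{-s}\mathfrak p(sT)\,ds\ge\frac{\mathfrak p(T)}{e}.
\]
By Minkowski's inequality, this averaging operation is bounded on $L^d(\R_+)$. So if $c\in L^d$, the resolvent lemma gives $\mathfrak p\in L^d$.

Conversely, if $\mathfrak p\in L^d$, the substitution $\omega=1/T$ gives
\[
\int_0^{\lambda_0}(1+H(\omega))^d\,\omega^{d-2}\,d\omega<\infty .
\]
Let $\mathcal F\ge0$ be a Fej\'er kernel whose Fourier transform is supported in $(-\lambda_0/2,\lambda_0/2)$. For small $\e>0$, let $v_\e$ be the convolution of $\mathcal F$ with $e^{-\e t}c(t)$. By the resolvent lemma,
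\[
|\widehat v_\e(\omega)|=|\widehat{\mathcal F}(\omega)\,G(\e+i\omega)|\le C\,(1+H(|\omega|))\,1_{|\omega|<\lambda_0}.
\]
The Hardy--Littlewood inequality \cite[Chapter IV]{Ti} states that $\int|v|^d\le C\int|\widehat v(\omega)|^d|\omega|^{d-2}d\omega$ for $d\ge2$. Letting $\e\to0$, we get $\mathcal F*c\in L^d$. Since $u\le C\,\mathcal F*c$ at large times, \eqref{Ld} follows.

Write $u_k:=u(k\tau)$. By \eqref{Ld} and the bound $u(t+s)\le e^{K|s|}u(t)$, condition (a) is equivalent to $\sum_ku_k^d=\infty$.

\smallskip\noindent\emph{Proof that (a) implies (b).}
Fix a compact set $A$ and $0\le j\le d$, and let
\[
S_N:=\sum_{k=1}^N\prod_{i=-j}^{d-j}1_A\circ g_{ik\tau}.
\]
We claim that $\|S_N\|\le Ca_d(N)$.

The $(k,l)$ term of $\|S_N\|^2$ involves the $2d+1$ times $0$, $ik$, $il$, in units of $\tau$, where $-j\le i\le d-j$ and $i\ne0$. Divide the pairs $(k,l)$ into boundedly many classes according to the order of these times, breaking ties arbitrarily. Within a class, the $2d$ consecutive gaps are nonzero integer linear forms in $(k,l)$, with values in $[0,N]$.

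At most $d$ of these forms are mutually proportional. Indeed, at most $d$ gaps join two multiples of $k$, and at most $d$ join two multiples of $l$. The others are $\pm(ik-i'l)$ with $ii'\ne0$, and among proportional forms of this kind $i$ determines $i'$.

List the forms with proportional ones next to each other, and pair the $m$-th with the $(m+d)$-th. This gives $d$ pairs $(L_m,L_m')$ of independent forms. By \eqref{multi} and H\"older's inequality, the class contributes at most
\[
C\sum_{k,l}\prod_{m=1}^du_{L_m}u_{L'_m}\le C\prod_{m=1}^d\Big(\sum_{k,l}u_{L_m}^du_{L'_m}^d\Big)^{1/d}\le C\Big(\sum_{k=0}^Nu_k^d\Big)^2,
\]
because $(k,l)\mapsto(L_m,L'_m)$ is injective. This proves the claim.

Hence $\int_ES_N\,d\mu\le Ca_d(N)\mu(E)^{1/2}$ for every Borel set $E$. So, for subsets of $A$, changing $A_j$ by a set of measure $\e\le1$ changes the left side of \eqref{RWM} by at most $C\sqrt\e$, uniformly in $N$. For sets in $\J$, \eqref{RWM} follows from \eqref{Mix} and $a_d(N)\to\infty$. By approximation it holds for all precompact Borel sets.

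\smallskip\noindent\emph{Proof that (c) implies (a).}
Suppose that $\sum u_k^d<\infty$. Let $A$ be a precompact set of positive measure and let $E_k:=\bigcap_{i=0}^dg_{-ik\tau}A$. By \eqref{multi}, $A\setminus\bigcup_{k>N}E_k$ has positive measure for some $N$. Periodic points form a null set, so this set has a subset $A'$ of positive measure with $A'\cap g_{-k\tau}A'=\emptyset$ for $1\le k\le N$. Then $\bigcap_{i=0}^dg_{-ik\tau}A'=\emptyset$ for all $k\ge1$. \qed

\section*{\S4 Resolvent lemma}

In this section $V$ need not be recurrent, functions may be complex valued, and $R$ denotes various fixed radii. Let $\gen v:=\frac d{dt}v\circ g_t|_{t=0}$ be the skew-adjoint generator of the flow on $L^2(X)$.

\subsection*{Global norms}
Define
\[
\|v\|_*^2:=\int_X|v|_x^2\,d\mu(x),\qquad \Omega(v)^2:=\int_X(|v|^0_x)^2\,d\mu(x),
\]
\[
N_\eta(\Phi)^2:=\int_X\|\Phi\|^2_{C^\eta(B(x,1))}\,d\mu(x)\qquad(0<\eta\le1),
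\]
where $\eta=1$ refers to the Lipschitz norm. Then $\Omega(v)\le\|v\|_*\le C\|v\|$, and
\begin{equation}\label{dual}
|\la v,\Phi\ra|\le C\|v\|_*N_1(\Phi),\qquad \|v\|_*\le C\sup_{N_\gamma(\Phi)\le1}|\la v,\Phi\ra| .
\end{equation}
For the first inequality, write $\Phi=\int_Y\chi_x\Phi\,d\mu(x)$ and use \eqref{U}. For the second, choose equivariantly $\phi_x\in\T_x$ with $|\int v\phi_x\,d\mu|\ge\frac12|v|_x$. For $z\in L^2(X)$, the function $\Phi=\int_Yz(x)\phi_x\,d\mu(x)$ has $N_\gamma(\Phi)\le C\|M_R|z|\|\le C\|z\|$. Apply \eqref{U} and take the supremum over $\|z\|\le1$.

\subsection*{Smoothing to the base}
Let $k(z,z')$ be a nonnegative smooth bump function of $d(z,z')^2$ on $\widetilde V\times\widetilde V$, normalized to have integral $1$ in $z'$. By \eqref{Curv}, its derivatives of order at most $3$ are bounded. For $v\in L^2(X)$, define a function on $V$ by
\[
\bar v(z):=\int_Yk(z,\pi y)\,v(y)\,d\mu(y).
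\]
Then $\|\bar v\|\le C\|v\|$. We claim that
\begin{equation}\label{smooth}
\begin{gathered}
\|v-\bar v\|_*+\|\nabla\bar v\|+N_1(\gen\bar v)\le C\,\Omega(v),\\
N_1(\bar v)\le C\,(\|\bar v\|+\Omega(v)).
\end{gathered}
\end{equation}

Let $\phi$ be Lipschitz, with integral zero and support in $B(x,R)$. Using a partition of unity, and moving mass along chains of overlapping balls, write it as a sum of at most $C_R$ functions of integral zero. Each can be taken with support in a ball of radius $r/4$ centred in $B(x,R)$, and with Lipschitz norm at most $C_R\|\phi\|_{\rm Lip}$. Such a summand is a multiple of a member of $\T_y^0$ for every $y$ within $r/2$ of the centre. Hence
\begin{equation}\label{chain}
\Big|\int_Yv\phi\,d\mu\Big|\le C_R\|\phi\|_{\rm Lip}\int_{B(x,R+1)}|v|_y^0\,d\mu(y).
\end{equation}

The first and second $z$-derivatives of $k(z,\pi y)$ are Lipschitz in $y$ and have integral zero. So \eqref{chain} bounds $\nabla\bar v$ and $\nabla^2\bar v$ uniformly on unit balls. This gives all of \eqref{smooth} except the estimate for $v-\bar v$.

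For that estimate, take $\phi\in\T_x$. Let $\phi_1$ be the multiple of $\chi_x$ with the same integral as $\phi$, and let $\phi_2(y):=\int k(\pi y',\pi y)\phi(y')\,d\mu(y')$. Then
\[
\int(v-\bar v)\phi\,d\mu=\int v(\phi-\phi_1)\,d\mu+\int v(\phi_1-\phi_2)\,d\mu .
\]
Here $\phi-\phi_1\in C\T^0_x$, and \eqref{chain} applies to $\phi_1-\phi_2$. This proves \eqref{smooth}.

\subsection*{The unstable energy}
From now on write $h=h_\lambda$ and $G=G(\lambda)$, with $|\lambda|\le1$. Thus $h\in L^2(X)$ and
\[
\gen h=\lambda h-f .
\]

Let $\mathbb H$ be the Hilbert space of $v\in L^2(X)$ whose weak gradient along unstable leaves is in $L^2$. Let $\E(v):=\|\nabla^uv\|^2$, and use the same letter for the associated sesquilinear form. Since $\mu$ is invariant,
\begin{equation}\label{scale}
e^{-2bt}\E(v)\le\E(v\circ g_{-t})\le e^{-2t}\E(v)\qquad(t\ge0).
\end{equation}

For $v\in L^2(X)$, let $Av$ be the minimizer of $\|v-v'\|^2+\E(v')$ over $v'\in\mathbb H$, and let $J(v)$ be the minimum. Then
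\[
\la v,v'\ra=\la Av,v'\ra+\E(Av,v')\qquad(v'\in\mathbb H).
\]
The operator $A$ is self-adjoint with $0\le A\le1$, and $J(v)=\|v\|^2-\la v,Av\ra$. For $v\in\mathbb H$ we have $\E(Av)\le J(v)\le\E(v)$.

Put
\[
E:=1+\E(Ah)^{1/2}.
\]
Using $(Ah)\circ g_{-t}$ as a competitor, we get from \eqref{scale} that
\[
J(h\circ g_{-t})\le J(h)-(1-e^{-2t})\,\E(Ah)\qquad(t\ge0).
\]
The left side has derivative $2\Re\la\gen h,Ah\ra$ at $t=0$. Since $\la h,Ah\ra\ge0$, we conclude that
\begin{equation}\label{diss}
\E(Ah)\le-\Re\la\gen h,Ah\ra\le\Re\la f,Ah\ra .
\end{equation}

Next we show that the same quantity controls all finer scales:
\begin{equation}\label{fine}
\|h-Ah\|_*\le CE .
\end{equation}
Let $\E_j(v):=\E(v\circ g_{-j})$. The operator associated with $\E_j$ is $A_jv=(A(v\circ g_{-j}))\circ g_j$. By \eqref{scale}, $A_jv\to v$ in $L^2$. The equations defining $A_jh$ and $A_{j+1}\Phi$ give
\[
\la A_{j+1}h-A_jh,\Phi\ra=(\E_j-\E_{j+1})(A_jh,A_{j+1}\Phi).
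\]
As $0\le\E_j-\E_{j+1}\le\E_j\le e^{2b}\E_{j+1}$, it follows that
\begin{equation}\label{tel}
|\la h-Ah,\Phi\ra|\le e^b\sum_{j\ge0}\E_j(A_jh)^{1/2}\,\E_{j+1}(A_{j+1}\Phi)^{1/2}.
\end{equation}
For the first factor, use
\[
h\circ g_{-j}=e^{-\lambda j}h+\int_0^je^{-\lambda t}f\circ g_{t-j}\,dt .
\]
With \eqref{scale}, this gives
\[
\E_j(A_jh)^{1/2}=\E(A(h\circ g_{-j}))^{1/2}\le\E(Ah)^{1/2}+\E(f)^{1/2}\le CE .
\]
For the second factor, let $\Phi_\e$ be the average of $\Phi$ against the normalized kernel $(\e-d(x,y))_+$ on $Y$. Then $\|\Phi-\Phi_\e\|\le\e^\gamma N_\gamma(\Phi)$ and $\E(\Phi_\e)^{1/2}\le C\e^{\gamma-1}N_\gamma(\Phi)$. With $\e=e^{-j}$, $j\ge1$, minimality gives
\[
\E_j(A_j\Phi)\le\|\Phi-\Phi_\e\|^2+e^{-2j}\E(\Phi_\e)\le Ce^{-2\gamma j}N_\gamma(\Phi)^2 .
\]
So \eqref{tel} is at most $CE\,N_\gamma(\Phi)$, and \eqref{fine} follows from \eqref{dual}.

By \eqref{diss}, \eqref{fine} and \eqref{dual}, we have $\E(Ah)\le|G|+CE$. Therefore
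\begin{equation}\label{EG}
E^2\le C(1+|G|).
\end{equation}

\subsection*{A quantitative Hopf argument}
Fix smooth probability densities $\xi$ on $D$ and $\zeta$ on $(-1,1)$, with compact supports. Given $\phi\in\T^0_x$, put
\[
\varphi_1(p,q):=w(p,q)\int\phi\,ds,\qquad\varphi_2(q):=\int\varphi_1\,dp ,
\]
so that $\int\varphi_2\,dq=0$. By (P2),
\begin{align*}
\phi^s&:=w^{-1}\big(\varphi_1(p,q)-\xi(p)\varphi_2(q)\big)\,\zeta(s)\ \in\ C\T_x^s,\\
\phi^u&:=w^{-1}\xi(p)\,\varphi_2(q)\,\zeta(s+\beta(p,q))\ \in\ C\T_x^u .
\end{align*}
The remainder $\phi-\phi^s-\phi^u$ has zero integral in $s$ for every $(p,q)$. So it is the $s$-derivative of a member of $C\T_x$. Integrating by parts, we obtain
\[
|h|_x^0\le C\big(|h|_x^s+|h|_x^u+|\gen h|_x\big).
\]

We estimate the $L^2(X)$ norms of the three terms. By \eqref{Poi}, the first is at most
\[
C\int_0^\infty\|\nabla^s(f\circ g_t)\|\,dt\le C\int_0^\infty e^{-t}\,dt .
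\]
By \eqref{Poi} and \eqref{fine}, the second is at most $\|h-Ah\|_*+C\E(Ah)^{1/2}\le CE$. By \eqref{smooth}, the third is at most
\[
\|f\|_*+|\lambda|\,\|h\|_*\le C+C|\lambda|\big(\Omega(h)+\|\bar h\|\big).
\]
Since $\Omega(h)$ is finite, it follows for small $|\lambda|$ that
\begin{equation}\label{hopf}
\Omega(h)\le C\big(E+|\lambda|\,\|\bar h\|\big).
\end{equation}

\subsection*{Proof of the resolvent lemma}
Let $v\in L^2(X)$. Pairing the equation $f=\lambda h-\gen h$ with $\bar v$ gives
\[
\la f,\bar v\ra=\lambda\la h,\bar v\ra+\la h,\gen\bar v\ra .
\]
On each fibre of $\pi$, the function $\gen\bar v=d\bar v$ is odd and $\bar h$ is constant. So $\la\bar h,\gen\bar v\ra=0$. By \eqref{dual} and \eqref{smooth},
\begin{equation}\label{sector}
\big|\la f,\bar v\ra-\lambda\la\bar h,\bar v\ra\big|\le C\,\Omega(h)\big(\Omega(v)+|\lambda|\,\|\bar v\|\big).
\end{equation}
They also give
\begin{equation}\label{fv}
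|\la f,v-\bar v\ra|\le C\,\Omega(v).
\end{equation}

Put $Q(v):=|\lambda|\,\|\bar v\|^2+\Omega(v)^2$. Taking $v=h$ in \eqref{sector} and \eqref{fv}, and using \eqref{hopf}, we get
\[
Q(h)\le|G|+CQ(h)^{1/2}+CE^2+C|\lambda|\,Q(h).
\]
For small $|\lambda|$, this and \eqref{EG} give
\begin{equation}\label{QG}
Q(h)\le C(1+|G|).
\end{equation}

Write $H=H(|\lambda|)$. As $V$ is complete, $\bar h$ lies in the form domain of $\Delta$, so
\[
|\la f,\bar h\ra|=|\la f_V,\bar h\ra|\le H^{1/2}\big(|\lambda|\,\|\bar h\|^2+\|\nabla\bar h\|^2\big)^{1/2}\le CH^{1/2}Q(h)^{1/2}.
\]
With \eqref{fv} and \eqref{QG}, this yields $|G|\le C(1+H)^{1/2}(1+|G|)^{1/2}$. Hence $1+|G|\le C(1+H)$.

For the reverse inequality take $v:=(|\lambda|+\Delta)^{-1}f_V$, so that
\[
H=\la f,v\ra=|\lambda|\,\|v\|^2+\|\nabla v\|^2 .
\]
The Poincar\'e inequality on balls in $\widetilde V$ gives $\Omega(v)\le C\|\nabla v\|$, so $Q(v)\le CH$. By \eqref{sector} and \eqref{fv},
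\[
H\le C\big(1+Q(h)^{1/2}\big)Q(v)^{1/2}\le C(1+|G|)^{1/2}H^{1/2}.
\]
This proves (i).

Finally let $\phi\in C_c^\infty(X)$ with $\mu(\phi)=0$. Then $|\la h-\bar h,\phi\ra|\le C_\phi\Omega(h)$. The Poincar\'e inequality on a smooth, connected, precompact domain of $V$ containing $\pi(\operatorname{supp}\phi)$ gives $|\la\bar h,\phi\ra|\le C_\phi\|\nabla\bar h\|$. So (ii) follows from \eqref{smooth} and \eqref{QG}. \qed

\section*{\S5 Slow variation lemma}

Here $V$ is recurrent. We use the notation and estimates of the proof of theorem 1.

\subsection*{Proof of (i)}
Let $B$ be a small cell and $m(t):=m_t(B,B)$. By \eqref{C2} and \eqref{har}, there are $C,\ell\ge1$ with the following property. For all $t,s\ge0$, some $t'\in[t+s,t+s+\ell]$ satisfies
\[
m(t')\ge C^{-1}m(t)\,m(s).
\]
By \eqref{div}, there are arbitrarily large $s$ with $m(s)\ge s^{-2}$. For such an $s$ we obtain times $t_1=s,t_2,\dots$, with gaps in $[s,s+\ell]$ and $m(t_j)\ge(Cs^2)^{-j}$. Now $m$ is at most a constant multiple of $u$ by \eqref{multi}, and $\log u$ is Lipschitz. Hence
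\[
\liminf_{t\to\infty}\frac{\log u(t)}t\ge-\frac{\log(Cs^2)}s .
\]
Let $s\to\infty$, and recall that $u$ is bounded. \qed

\subsection*{The rigidity lemma statement}
Call a pair $(F^-,F^+)$ of positive continuous functions on $Y$ \emph{$\delta$-adapted} if
\begin{itemize}
\item $\log F^-$ and $\log F^+$ are $K$-Lipschitz along orbits;
\item $\log F^-$ has oscillation at most $\delta$ on each unstable plaque;
\item $\log F^+$ has oscillation at most $\delta$ on each stable plaque.
\end{itemize}

\begin{rigid}
Let $|\tau|\le1$ and $\e>0$. There are $\delta>0$ and $C_\e$ such that, for every $\delta$-adapted pair and every $x\in Y$,
\begin{multline*}
\Big|\int_Y\chi_x\,F^-\,(F^+\circ g_\tau-F^+)\,d\mu\Big|\\
\le\e\int_{B_x}F^-F^+\,d\mu+C_\e\big(|F^-F^+|_x^u+|F^-F^+|_x^s\big).
\end{multline*}
\end{rigid}

\subsection*{Proof of (ii) given the rigidity lemma}
\

\smallskip\noindent\emph{Reduction to adapted pairs.}
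Any $\phi\in C_c^\infty(X)$ equals $(\phi-K^{-2}\gen^2\phi)^*$. Any real member of $C_c^\infty(X)$ is a difference of two members which are $\ge f$. So it suffices to show that
\begin{equation}\label{goal}
c_{t+\tau}(\phi^*,\psi^*)-c_t(\phi^*,\psi^*)=o(u(t))
\end{equation}
for $|\tau|\le1$ and $\phi,\psi\ge f$ in $C_c^\infty(X)$. The case $\phi=\psi=f$ is the assertion about $u$, and general $\tau$ follows by iteration.

By \eqref{har} and evenness, $c_t(\phi,\psi)\le C\sum_{j,\pm}c_{t\pm\ell_j}(f,f)$ for all real $t$. Convolving with $\kappa*\kappa$, we get
\[
u(t)\le c_t(\phi^*,\psi^*)\le Cu(t).
\]
Since $\|Dg_s\|\le Ce^{b|s|}$ and $K-b=nb$, we have $\phi^*+|\nabla\phi^*|\le C\varrho$, and likewise for $\psi$. Put
\[
\phi_t:=\phi^*+e^{-t/4}\varrho,\qquad\psi_t:=\psi^*+e^{-t/4}\varrho .
\]
Replacing $\phi^*,\psi^*$ by $\phi_t,\psi_t$ changes both correlations in \eqref{goal} by $O(e^{-t/4})$, which is $o(u(t))$ by (i). In particular $Z:=c_t(\phi_t,\psi_t)\asymp u(t)$.

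The functions $\log\phi_t$ and $\log\psi_t$ are $Ce^{t/4}$-Lipschitz, and they are $K$-Lipschitz along orbits. For integers $k\in[t/3,2t/3]$, let
\[
F_k^-:=\phi_t\circ g_{-k},\qquad F_k^+:=\psi_t\circ g_{t-k}.
\]
This pair is $Ce^{-t/12}$-adapted, and $\mu(F_k^-F_k^+)=Z$.

\smallskip\noindent\emph{Uniformity along the leaves.}
We claim that
\begin{equation}\label{flat}
\frac1t\sum_{t/3\le k\le2t/3}\int_X\big(|F_k^-F_k^+|^u_x+|F_k^-F_k^+|^s_x\big)\,d\mu(x)=o(Z).
\end{equation}
Choose equivariantly $\phi_{k,x}\in\T_x^u$ with $\int F_k^-F_k^+\phi_{k,x}\,d\mu\ge\frac12|F_k^-F_k^+|_x^u$. Put
\[
\Phi_k:=\int_Y\phi_{k,x}\,d\mu(x),
\]
and let $\Phi_k:=0$ for integers $k$ outside $[t/3,2t/3]$. These are functions on $X$ with uniformly bounded $C^\gamma$ norms.

Suppose that $v>0$ is integrable on $X$, and that $\log v$ has oscillation at most $\omega$ on each unstable plaque, where $\omega$ is bounded. As $\phi_{k,x}$ has mean zero on these plaques, $|\int v\phi_{k,x}\,d\mu|\le C\omega\int_{B_x}v\,d\mu$. By \eqref{U},
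\begin{equation}\label{bal}
|\mu(v\Phi_k)|\le C\omega\,\mu(v).
\end{equation}

For small $\theta>0$, define
\[
v_0:=\varrho,\qquad v_{k+1}:=\big(v_k\,(1+\theta\Phi_k)\big)\circ g_{-1}.
\]
Since $g_{-1}$ contracts unstable leaves, the oscillation of $\log v_k$ on unstable plaques is at most $Ce^{-k}+C\theta\sum_{j\ge1}e^{-\gamma j}$. So \eqref{bal} gives
\[
\mu(v_{k+1})\le\big(1+C\theta(\theta+e^{-k})\big)\mu(v_k).
\]
Therefore
\[
\int_X\varrho\prod_k(1+\theta\,\Phi_k\circ g_k)\,d\mu\le Ce^{C\theta^2t}.
\]

The probability measure $\mathbb P:=Z^{-1}\phi_t\cdot(\psi_t\circ g_t)\,\mu$ has density at most $C\varrho/Z$. Jensen's inequality and the bound $\log(1+\theta\Phi_k)\ge\theta\Phi_k-C\theta^2$ give
\[
\theta\sum_k\int\Phi_k\circ g_k\,d\mathbb P\le\log(C/Z)+C\theta^2t .
\]
On the other hand, by \eqref{U},
\[
\int\Phi_k\circ g_k\,d\mathbb P=\frac{\mu(F_k^-F_k^+\Phi_k)}Z\ge\frac1{2Z}\int_X|F_k^-F_k^+|^u_x\,d\mu(x).
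\]
By (i), $\log(C/Z)=o(t)$. Divide by $\theta t$, let $t\to\infty$, and then let $\theta\to0$. This proves the unstable half of \eqref{flat}. The stable half is the same argument for the reversed flow, with $\phi_t$ and $\psi_t$ exchanged and with the times $t-k$ in place of $k$.

\smallskip\noindent\emph{Conclusion.}
By \eqref{flat}, there is $k=k(t)$ for which the integral in \eqref{flat} is $o(Z)$. Given $\e>0$, the rigidity lemma applies to $(F_k^-,F_k^+)$ for all large $t$. Integrating it over $x\in X$ and using \eqref{U}, we get
\[
|c_{t+\tau}(\phi_t,\psi_t)-c_t(\phi_t,\psi_t)|\le C\e Z+C_\e\,o(Z).
\]
Since $\e$ is arbitrary, \eqref{goal} follows. \qed

\section*{\S6 Appendix}

We prove the rigidity lemma by compactness. Put $I:=\int_{B_x}F^-F^+\,d\mu$. The left side in the lemma is always at most $CI$. So it suffices to find $\delta>0$ such that, for $\delta$-adapted pairs,
\[
|F^-F^+|_x^u+|F^-F^+|_x^s\le\delta I
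\]
implies that the left side is at most $\e I$. Suppose that this fails for $\delta=1/j$, $j=1,2,\dots$, with functions $F_j^\pm$. In the coordinates of the relevant charts, denote the other data by $\beta_j,w_j,\chi_j$.

\subsection*{Passing to the limit}
By (P2), we may assume that $\beta_j\to\beta$ and $w_j\to w$ uniformly on $\overline D\times\overline D$, and that $\chi_j\to\chi$ uniformly. The function $\chi$ vanishes unless $p,q\in D$ and $|s|<1$. We have $\beta(p,0)=\beta(0,q)=0$, and $\beta\not\equiv0$ by (P3).

Let $f_j^-(p,s):=F_j^-(p,0,s)$ and $f_j^+(q,s):=F_j^+(0,q,s)$. For $|s|\le6$, up to factors tending uniformly to $1$,
\[
F_j^-(p,q,s)=f_j^-(p,s+\beta_j(p,q)),\qquad F_j^+(p,q,s)=f_j^+(q,s).
\]
Multiply $F_j^\pm$ by constants so that $\int_Df_j^\pm(\cdot,0)=1$. Then $I\asymp1$.

The measures $f_j^-(p,s)\,dp$ and $f_j^+(q,s)\,dq$ on $\overline D$ change by a factor at most $e^{K|s-s'|}$ when $s$ is replaced by $s'$. So, along a subsequence, they converge weakly for every $s$, and the limits have the same property. The limits can therefore be written as
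\[
f^-(p,s)\,\sigma^-(dp),\qquad f^+(q,s)\,\sigma^+(dq).
\]
Here $\sigma^\pm$ are probability measures on $\overline D$, and $f^\pm>0$ are Borel functions with $f^\pm(\cdot,0)=1$ whose logarithms are $K$-Lipschitz in $s$.

Let $\Phi_j\to\Phi$ uniformly, where these are continuous functions on $\overline D\times\overline D\times\R$ vanishing for $|s|\ge5$. For $\tau'\in\{0,\tau\}$,
\begin{multline}\label{conv}
\int\Phi_j\,F_j^-\,(F_j^+\circ g_{\tau'})\,dp\,dq\,ds\\
\longrightarrow\int\Phi\,f^-(p,s+\beta(p,q))\,f^+(q,s+\tau')\,\sigma^-(dp)\,\sigma^+(dq)\,ds .
\end{multline}
Indeed, by a continuous partition of unity we may suppose that $\beta$ is nearly constant on the supports. Replacing $\beta_j$ and $\beta$ by a constant then changes the integrands by factors close to $1$. For constant $\beta$, \eqref{conv} is weak convergence of product measures, integrated in $s$.

Apply \eqref{conv} with $\Phi_j=\chi_jw_j$. By our supposition,
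\begin{equation}\label{nonzero}
\int\chi w\,f^-(p,s+\beta)\big(f^+(q,s+\tau)-f^+(q,s)\big)\,\sigma^-(dp)\,\sigma^+(dq)\,ds\ne0 .
\end{equation}
In particular $\sigma^-(D)>0$ and $\sigma^+(D)>0$.

\subsection*{The stable test functions}
Let $\zeta_1,\zeta_2\in C_c^\infty(D)$ and $\zeta_3\in C_c^\infty(-4,4)$. If $\int\zeta_1=0$, then $w_j^{-1}\zeta_1(p)\zeta_2(q)\zeta_3(s)$ is a bounded multiple of a member of $\T^s_x$. Its $\mu$-integral against $F_j^-F_j^+$ therefore tends to $0$. Since $\zeta_2,\zeta_3$ are arbitrary and $f^+>0$, \eqref{conv} gives
\[
\int\zeta_1(p)\,f^-(p,s+\beta(p,q))\,\sigma^-(dp)=0
\]
for $\sigma^+\times\mathrm{Leb}$-almost every $(q,s)\in D\times(-4,4)$. The left side is continuous in $(q,s)$, so this holds for all $q\in D\cap\operatorname{supp}\sigma^+$ and $|s|<4$.

Fix one such $(q,s)$ and vary $\zeta_1$. The measure $f^-(p,s+\beta(p,q))\,\sigma^-(dp)$ is then a positive multiple of Lebesgue measure on $D$. Hence $\operatorname{supp}\sigma^-\supset D$.

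\subsection*{The unstable test functions}
Now use $w_j^{-1}\zeta_1(p)\zeta_2(q)\zeta_3(s+\beta_j)$ with $\int\zeta_2=0$, which is a bounded multiple of a member of $\T_x^u$. Substitute $\rho=s+\beta(p,q)$ in the limit. As $\sigma^-$ has full support, the same reasoning shows that
\begin{equation}\label{leb}
f^+(q,\rho-\beta(p,q))\,\sigma^+(dq)=L(p,\rho)\,dq\quad\text{on }D
\end{equation}
for all $p\in D$ and $|\rho|<4$, where $L$ is positive and continuous.

Take $p=0$ and write $L(\rho):=L(0,\rho)$. Then $\sigma^+=L(0)\,dq$ on $D$. For a.e.\ $q\in D$, we have $f^+(q,\rho)=L(\rho)/L(0)$ for all rational $\rho\in(-4,4)$, and hence for all $|\rho|<4$.

For $|\rho|<3$, equation \eqref{leb} now says that $L(\rho-\beta(p,q))$ does not depend on $q$. Comparing with $q=0$, we get
\[
L(\rho-\beta(p,q))=L(\rho)\qquad(p,q\in D,\ |\rho|<3).
\]
The values of $\beta$ fill a nondegenerate interval containing $0$, so $L$ is constant on $(-3,3)$. Thus $f^+(q,s+\tau)=f^+(q,s)$ for $\sigma^+$-a.e.\ $q\in D$ and all $|s|<1$. This contradicts \eqref{nonzero}. \qed

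\end{document}
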